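\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,microtype}
\usepackage[left=3.6cm,right=3.6cm,top=3.2cm,bottom=2.75cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm (\alph{*})}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\sph}{\mathbb S^{n-1}}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\sobo}{\operatorname{W}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\besov}{\operatorname{B}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
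\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[$\lebe^1$-estimates on Lipschitz domains]{Limiting normals and\\ limiting $\lebe^1$-estimates on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $k$th order operators $\A$ and the Lipschitz domains $\Omega\subset\R^n$ for which
\[
\|D^{k-1}u\|_{\lebe^{\frac{n}{n-1}}(\Omega)}\leq c\big(\|\A u\|_{\lebe^1(\Omega)}+\|u\|_{\sobo^{k-1,1}(\Omega)}\big)
\]
holds for maps that are free on one part of $\partial\Omega$ and vanish on the rest. Besides ellipticity and cancellation, the condition is boundary ellipticity in every limit of normals of exterior balls that touch the free part. The same condition governs $\lebe^1$-traces and Korn inequalities. The coefficients of $\A$ may be Dini continuous, and no weaker modulus of continuity suffices.
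\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq2$, $k\geq1$, and let $V,W$ be finite dimensional real inner product spaces. We consider operators
\begin{equation}\label{eq:A}
\A u(x)=\sum_{|\alpha|=k}A_\alpha(x)\partial^\alpha u(x),\qquad u\in\hold_c^\infty(\R^n,V),
\end{equation}
with bounded coefficients $A_\alpha\colon\R^n\to\operatorname{Lin}(V,W)$, and ask when $\A u$ controls $u$ up to the boundary of an open set $\Omega$. An operator with constant coefficients and symbol $\A(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha$ is called
\begin{enumerate}
\item \emph{elliptic} if $\A(\xi)$ is injective for all $\xi\in\R^n\setminus\{0\}$;
\item \emph{boundary elliptic in direction} $\nu\in\sph$ if $\A(\xi+\imag\nu)$ is injective on $V+\imag V$ for all $\xi\in\R^n$;
\item \emph{canceling} if $\bigcap_{\xi\neq0}\operatorname{im}\A(\xi)=\{0\}$.
\end{enumerate}
For variable coefficients, $\A_x$ denotes the operator frozen at $x$.

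When $1<p<\infty$ and $\partial\Omega$ is smooth, the answer goes back to Aronszajn \cite{Aronszajn}: $\A u$ controls $D^ku$ in $\lebe^p$, up to lower order terms, exactly when $\A$ is elliptic and boundary elliptic in the normal direction. For $p=1$ such control is ruled out by Ornstein's non-inequality \cite{Ornstein}. What survives is the Sobolev inequality. After the work of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite[Thm.~1.3]{VS} proved for constant coefficients that
\begin{equation}\label{eq:VS}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(\R^n)}\leq c\|\A u\|_{\lebe^1(\R^n)}\quad\text{for }u\in\hold_c^\infty(\R^n,V)
\end{equation}
holds if and only if $\A$ is elliptic and canceling. Hounie and Picon \cite{HP} obtained a local version for smooth coefficients.

Estimates up to a free boundary are known in two extreme situations. In the first, $\A$ is \emph{$\C$-elliptic}, that is, elliptic and boundary elliptic in every direction. Then Smith's formulas \cite{Smith} are available, and Sobolev, trace and Korn inequalities hold on large classes of domains \cite{GR,BDG,DG}; see \cite{GST,DGS} for recent developments. In the second, $\Omega$ is a halfspace. Gmeineder, Rai\c{t}\u{a} and Van Schaftingen \cite{GRVS} showed that the Sobolev inequality then holds exactly when $\A$ is elliptic and boundary elliptic in the normal direction. They also point out that on other domains a trace inequality must constrain the normals, and leave this question for later work.

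The halfspace theorem does not extend by perturbation. Flattening the boundary and freezing the coefficients produce errors of size $\varepsilon|D^ku|$, which Ornstein's theorem prevents us from absorbing in $\lebe^1$. At a Lipschitz boundary the errors are not even small, and it is unclear which directions should count as normal. The normals that exist almost everywhere are too few, and their convex hull is too large (Example~\ref{ex:corners}).

We show that the right directions are those seen from outside. We call $\nu\in\sph$ a \emph{proximal normal} of $\Omega$ at $x\in\partial\Omega$ if
\[
B(x-r\nu,r)\cap\Omega=\emptyset\quad\text{for some }r>0.
\]
Limits of proximal normals are called \emph{limiting normals}. Up to orientation, they generate the limiting normal cone of variational analysis \cite[Chpt.~6]{RW}. Our first result contains the Sobolev inequality of \cite{GRVS} as the case of linear $\varphi$.

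\begin{theorem}\label{thm:graph}
Let $\A$ have constant coefficients, let $\varphi\colon\R^{n-1}\to\R$ be Lipschitz, and put $\Omega=\{x_n>\varphi(x')\}$. The following are equivalent:
\begin{enumerate}
\item $\A$ is elliptic, and boundary elliptic in every direction in the closure of the set of proximal normals of $\Omega$.
\item There is $c>0$ such that
\begin{equation}\label{eq:graph}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(\Omega)}\leq c\|\A u\|_{\lebe^1(\Omega)}\quad\text{for }u\in\hold_c^\infty(\R^n,V).
\end{equation}
\end{enumerate}
\end{theorem}

Now let $\Omega$ be a bounded Lipschitz domain, so that $\Omega$ is locally a rotated Lipschitz epigraph. We split its boundary into a relatively open free part $\Gamma$ and a clamped part $\Sigma=\partial\Omega\setminus\Gamma$. We assume that $\Sigma$ is \emph{thick}: there is $\kappa_0>0$ such that for $x\in\Sigma$ and $0<r<1$ some $y\in\partial\Omega$ satisfies
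\[
\partial\Omega\cap B(y,\kappa_0r)\subset\Sigma\cap B(x,r).
\]
Both $\Sigma=\emptyset$ and $\Sigma=\partial\Omega$ are allowed. We put
\begin{align*}
\hold_\Gamma^\infty&\coloneqq\{u\in\hold_c^\infty(\R^n,V)\colon \spt u\cap\Sigma=\emptyset\},\\
\mathcal N(\Gamma)&\coloneqq\overline{\{(x,\nu)\colon x\in\Gamma,\ \nu\text{ is a proximal normal of $\Omega$ at }x\}}.
\end{align*}
Writing $a=(A_\alpha)_\alpha$ and $\omega_a(t)=\sup_{|x-y|\leq t}|a(x)-a(y)|$, we say that $\A$ has \emph{Dini coefficients} if $\int_0^1\omega_a(t)\dif t/t<\infty$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded Lipschitz domain, let $\partial\Omega\setminus\Gamma$ be thick, and let $\A$ have Dini coefficients. The following are equivalent:
\begin{enumerate}
\item $\A_x$ is elliptic and canceling for all $x\in\overline\Omega$, and boundary elliptic in direction $\nu$ for all $(x,\nu)\in\mathcal N(\Gamma)$.
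\item There is $c>0$ such that
\begin{equation}\label{eq:sob}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(\Omega)}\leq c\big(\|\A u\|_{\lebe^1(\Omega)}+\|u\|_{\sobo^{k-1,1}(\Omega)}\big)\quad\text{for }u\in\hold_\Gamma^\infty.
\end{equation}
\end{enumerate}
\end{theorem}

If $\Gamma=\partial\Omega$, every direction is the normal of a supporting halfspace. For constant coefficients we thus recover the $\C$-ellipticity condition of \cite{GR}. Behind Theorem~\ref{thm:main} is a trace and extension theorem, which also solves Aronszajn's problem on Lipschitz domains.

\begin{theorem}\label{thm:trace}
In the setting of Theorem~\ref{thm:main}, let $\A_x$ be elliptic for all $x\in\overline\Omega$. The following are equivalent, with constants independent of $u\in\hold_\Gamma^\infty$:
\begin{enumerate}
\item $\A_x$ is boundary elliptic in direction $\nu$ for all $(x,\nu)\in\mathcal N(\Gamma)$.
\item Each $u$ agrees on $\Omega$ with some $Eu\in\sobo^{k,1}(\R^n,V)$ such that
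\[
\|Eu\|_{\sobo^{k,1}(\R^n\setminus\overline\Omega)}\leq c\big(\|\A u\|_{\lebe^1(\Omega)}+\|u\|_{\sobo^{k-1,1}(\Omega)}\big).
\]
\item We have the trace inequality
\begin{equation}\label{eq:trace}
\|D^{k-1}u\|_{\lebe^1(\partial\Omega)}\leq c\big(\|\A u\|_{\lebe^1(\Omega)}+\|u\|_{\sobo^{k-1,1}(\Omega)}\big).
\end{equation}
\item For some, or equivalently for all, $1<p<\infty$ we have
\begin{equation}\label{eq:korn}
\|D^ku\|_{\lebe^p(\Omega)}\leq c\big(\|\A u\|_{\lebe^p(\Omega)}+\|u\|_{\sobo^{k-1,p}(\Omega)}\big).
\end{equation}
\end{enumerate}
\end{theorem}

In particular, the validity of \eqref{eq:korn} depends neither on $p$ nor on the size of the Lipschitz constant. To our knowledge, the equivalence of (a) and (d) is new even for $p=2$. Interior ellipticity is not assumed in the trace theorems of \cite{GRVS}, but it cannot be omitted there or here; see Remark~\ref{rem:hyp}.

For $p>1$, continuous coefficients can be frozen. For $p=1$, the Dini condition is exactly what is needed.

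\begin{theorem}\label{thm:sharp}
Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(t)\dif t/t=\infty$. There is a first order operator $\A$ on $\R^4$, elliptic and canceling at every point and with $\omega_a\leq c\,\omega$, for which \eqref{eq:sob} fails with $\Omega=B(0,1)$ and $\Gamma=\emptyset$.
\end{theorem}

The operator is a small perturbation of the Hodge system on $2$-forms, the model case of \cite{BB,LS}. For a related role of the Dini condition in divergence form equations, see \cite{JMVS}.

Our proofs use no representation formula on $\Omega$. Solutions of $\A_xw=0$ continue analytically out of a ball at any point where the normal is boundary elliptic, as in the theorems of Zerner \cite{Zerner} and Bony--Schapira \cite{BS}. This requires \emph{interior} balls, whereas our hypothesis concerns \emph{exterior} balls. The two are linked by parallel sets: an exterior ball of a closed set $X$ gives an interior ball of $\{\dist(\cdot,X)<t\}$ with the same normal. This is the mechanism of the comparison principle for viscosity solutions \cite{CL}. We obtain continuation across the Lipschitz boundary by a definite distance, and hence decay of the oscillation of $D^{k-1}u$ from one Whitney layer to the next. Summing over the layers bounds a full gradient $D^kEu$ outside $\Omega$, although $D^ku$ is not controlled inside. For $\C$-elliptic operators, such a reduction to $\sobo^{k,1}$ was carried out in \cite{BDG,DG} using the finite dimensional nullspace, which is not available here.

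We treat only free and clamped boundary conditions. General boundary operators, as in \cite{BrVS} and \cite[Open Problem~3.3]{VSsurvey}, are not considered.

Section~\ref{sec:cont} contains the continuation theorem and Section~\ref{sec:dini} the full space estimates for Dini coefficients. In Section~\ref{sec:ext} we construct the extension. Theorems~\ref{thm:graph}--\ref{thm:trace} are proved in Section~\ref{sec:proofs}. In Section~\ref{sec:sharp} we prove Theorem~\ref{thm:sharp} and discuss the remaining hypotheses.

\section{Analytic continuation across Lipschitz graphs}\label{sec:cont}

In Sections~\ref{sec:cont}--\ref{sec:ext} we fix an elliptic operator $\A_0$ with constant coefficients $a_0$, and a compact set $N\subset\sph$ of directions in which $\A_0$ is boundary elliptic. A \emph{solution} is a map $w$ with $\A_0w=0$. For maps with values in $V$-valued tensors this is meant componentwise.

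Let $P_1,\dots,P_M$ be the maximal minors of $\A_0(\zeta)$. They are real homogeneous polynomials of degree $d=k\dim V$, and they all vanish at $\zeta\in\C^n$ exactly when $\A_0(\zeta)$ is not injective. By Cramer's rule, every solution satisfies $P_i(\partial)w=0$. The polynomial $P_0=\sum_iP_i^2$ is elliptic, so solutions are real analytic and obey the usual interior estimates.

\subsection{Continuation out of a ball}
The elimination step in the next proof follows \cite{Smith,GRVS}.

\begin{lemma}\label{lem:ball}
There are $\gamma\in(0,1)$ and $c>0$ with the following property. If $\nu\in N$ and $w$ is a solution on $B(\nu,1)$ with $|w|\leq1$, then $w$ extends to a solution on $B(\nu,1)\cup B(0,\gamma)$ with $|w|\leq c$.
\end{lemma}

\begin{proof}
By compactness it suffices to treat all $\nu$ close to a given element of $N$, which we rotate to $e_n$.

The $P_i$ have no common zero in $(\R^{n-1}\setminus\{0\})\times\C$. For real $\zeta_n$ this is ellipticity. Otherwise we divide by $\operatorname{Im}\zeta_n$ and use boundary ellipticity. The coefficient of $\zeta_n^{2d}$ in $P_0$ is a nonzero constant. Expand the resultant with respect to $\zeta_n$, with formal degrees $2d$ and $d$, as
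\[
\operatorname{Res}\Big(P_0,\sum_it_iP_i\Big)=\sum_\beta t^\beta Q_\beta(\zeta').
\]
The $Q_\beta$ are real and homogeneous of degree $2d^2$, and they lie in the ideal generated by the $P_i$. Given a real $\zeta'\neq0$, we can choose $t\in\R^M$ such that $\sum_it_iP_i(\zeta',\cdot)$ vanishes at none of the finitely many roots of $P_0(\zeta',\cdot)$. Hence $Q=\sum_\beta Q_\beta^2$ is elliptic on $\R^{n-1}$. Every solution satisfies the tangential equation $Q(\partial')w=0$, and so do its derivatives.

Let $0<s<\frac12$ and $z=se_n$. The closed disc $\{x_n=s,\ |x'|\leq\sqrt s\}$ is contained in $B(e_n,1)$. A fixed neighbourhood of it is therefore contained in $B(\nu,1)$ for all $\nu$ close to $e_n$. On the disc we have $|\partial_n^jw|\leq c_s$ for $j<2d$. The Cauchy estimates for solutions of the elliptic equation $Q(\partial')g=0$ (see \cite[Sec.~4.4]{Hormander}), rescaled to the disc, give
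\[
|(\partial')^\beta\partial_n^jw(z)|\leq c_s(c_1/\sqrt s)^{|\beta|}|\beta|!\qquad\text{for }j<2d,
\]
where $c_1\geq1$ does not depend on $s$.

By repeated use of $P_0(\partial)w=0$, any derivative of $w$ of order $m$ is a linear combination of derivatives $(\partial')^\beta\partial_n^jw$ with $j<2d$ and $|\beta|+j=m$. The absolute values of the coefficients sum to at most $c_2^m$. Therefore
\[
|\partial^\alpha w(z)|\leq c_s(c_1c_2/\sqrt s)^{|\alpha|}|\alpha|!\qquad\text{for all }\alpha.
\]
So the Taylor series of $w$ at $z$ converges on $B(z,c_3\sqrt s)$ and is bounded there by a constant depending on $s$, while $c_3>0$ is independent of $s$. Its sum is a solution. It agrees with $w$ on the convex set $B(z,c_3\sqrt s)\cap B(\nu,1)$. We now fix $s$ so small that $c_3\sqrt s\geq2s$, and take $\gamma=s$.
\end{proof}

\subsection{Continuation out of an epigraph}
Given an $L$-Lipschitz function $\psi\colon\R^{n-1}\to\R$, we write
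\[
h(x)=x_n-\psi(x'),\qquad U=\{h>0\},\qquad\lambda=\sqrt{1+L^2},
\]
so that $h$ is $\lambda$-Lipschitz. For $y\in\R^{n-1}$, $r>0$ and $0<\tau<1$ we put
\[
Z_\tau(y,r)=\{x\colon|x'-y|<r,\ \tau r<h(x)<r\}.
\]
We also write $\osc(w;Z)=\inf_b\int_Z|w-b|\dif x$, the infimum being taken over constants $b$.

\begin{proposition}\label{prop:cont}
There are $\tau_0,\theta_0\in(0,\frac12)$ with $\theta_0\leq\tau_0$, and $C_0>0$, all depending only on $\A_0$, $N$ and $L$, with the following property. Suppose that $\psi(0)=0$ and that all proximal normals of $U$ at points with $|x'|<1$ belong to $N$. If $0<\theta\leq\theta_0$ and $w$ is a solution on $Z_{\theta/2}(0,1)$, then
\[
\osc\big(w;Z_{1/2}(0,\theta)\big)\leq C_0\,\theta^{n+1}\osc\big(w;Z_{\tau_0}(0,1)\big).
\]
\end{proposition}

The point is that neither $C_0$ nor the region on the right depends on $\theta$.

\begin{proof}
Let $\gamma$ be as in Lemma~\ref{lem:ball}, and put $\gamma_1=\gamma/(3\lambda)$ and $\gamma_2=\gamma_1/3$. Fix an integer $J$ that is minimal with $(1+\gamma_2)^J\geq4\lambda$. Set
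\[
R_0=\frac1{2\lambda},\qquad\tau_0=\frac{R_0}{24J},\qquad\theta_0=\frac{\tau_0}{4\lambda^2},\qquad t_j=(1+\gamma_2)^j\frac{\tau_0}\lambda,\qquad R_{j+1}=R_j-3t_j.
\]
Then $t_J\geq4\tau_0$, $t_j\leq4\tau_0$ for $j<J$, and $R_J\geq R_0/2\geq12\tau_0$.

Let $X=\{h\geq3\tau_0\}$, which is a translate of $\overline U$, and let $X_t=\{\dist(\cdot,X)<t\}$. We have
\begin{equation}\label{eq:parallel}
\{h>3\tau_0-t\}\subset X_t\subset\{h>3\tau_0-\lambda t\}\quad\text{and}\quad X_t+\mathcal K\subset X_t,
\end{equation}
where $\mathcal K=\{z_n\geq L|z'|\}$. Put $O_j=X_{t_j}\cap B(0,R_j)$.

Subtracting a constant and normalizing, we may assume that $\int_{Z_{\tau_0}(0,1)}|w|\dif x\leq1$, and we must bound the left-hand side by $C_0\theta^{n+1}$. Since $O_0\subset\{|x'|<\frac12,\ 2\tau_0<h<\frac12\}$, the restriction $w_0=w|_{O_0}$ is bounded by a constant $M_0$. We construct solutions $w_j$ on $O_j$, $j\leq J$, such that $w_{j+1}=w_j$ on $O_j\cap O_{j+1}$ and $|w_j|\leq c^jM_0$.

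Suppose that $w_j$ is given, and write $t=t_j$. Consider a point $y$ with
\begin{equation}\label{eq:y}
\dist(y,X)=t\quad\text{and}\quad|y|<R_j-2t.
\end{equation}
Let $x\in X$ be a nearest point to $y$ and put $\nu=(x-y)/t$. The ball $B(y,t)$ does not meet $X$. So $\nu$ is a proximal normal of $U$ at $x-3\tau_0e_n$, and $\nu\in N$. On the other hand,
\[
y+tB(\nu,1)=B(x,t)\subset O_j.
\]
Lemma~\ref{lem:ball} gives a solution $w^y$ on $B(y,\gamma t)$ with $|w^y|\leq c^{j+1}M_0$ that agrees with $w_j$ on $B(y,\gamma t)\cap B(x,t)$.

We claim that $w^y=w_j$ on all of $B(y,\gamma_1t)\cap X_t$. Let $z_1,z_2$ be points of this set and put $z_3=z_1+2\lambda\gamma_1te_n$. Both $z_3-z_1$ and $z_3-z_2$ belong to $\mathcal K$. By \eqref{eq:parallel}, the segments from $z_1$ and from $z_2$ to $z_3$ lie in $B(y,\gamma t)\cap X_t\subset O_j$. We can choose $z_1\in B(x,t)$, and the claim follows by analyticity.

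If $y,\tilde y$ satisfy \eqref{eq:y} and $B(y,\gamma_2t)$ meets $B(\tilde y,\gamma_2t)$, then the second ball is contained in $B(y,\gamma_1t)$. By the claim, $w^y$ and $w^{\tilde y}$ agree on its nonempty intersection with $X_t$, and hence on the whole ball. Thus $w_j$ and the $w^y$ define a single solution on $O_j\cup\bigcup_yB(y,\gamma_2t)$. This set contains $O_{j+1}$. Indeed, if $z\in O_{j+1}\setminus X_t$, then the segment from $z$ to a nearest point of $X$ contains a point $y$ with \eqref{eq:y} and $|z-y|<\gamma_2t$. This completes the induction.

By \eqref{eq:parallel}, $O_J$ contains $\{h>-\tau_0\}\cap B(0,12\tau_0)$, and in particular $B(0,\tau_0/\lambda)$. So $|Dw_J|\leq c$ on $B(0,\tau_0/(2\lambda))$, a ball that contains $Z_{1/2}(0,\theta)\subset B(0,2\lambda\theta)$. Finally, $w_J=w$ on $Z_{1/2}(0,\theta)$. To see this, join a point of that set vertically to the level $h=4\tau_0$. The segment lies in the domains of both maps, and they agree near its upper end. Hence $|w-w_J(0)|\leq c\theta$ on $Z_{1/2}(0,\theta)$, a set of measure $c\theta^n$.
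\end{proof}

\section{Estimates for operators with Dini coefficients}\label{sec:dini}

We write $q=\frac n{n-1}$ and measure the distance from $\A$ to $\A_0$ by
\[
[a]\coloneqq\|a-a_0\|_{\lebe^\infty}+\int_0^1\omega_a(t)\frac{\dif t}t.
\]
This quantity does not increase when $a$ is replaced by $a(x_0+r\,\cdot)$ with $0<r\leq1$. We use the inhomogeneous Besov spaces and Littlewood--Paley theory of \cite{Triebel}. We also need the following case of \cite[Thm.~1.4]{VS}: if $G=(G_\mu)_{|\mu|=m}\in\lebe^1(\R^n)$ and $\sum_\mu\partial^\mu G_\mu=0$, then
\begin{equation}\label{eq:cocanc}
\|G\|_{\sobo^{-1,q}(\R^n)}\leq c\|G\|_{\lebe^1(\R^n)}.
\end{equation}

The next proposition combines the annihilator of \cite{VS}, which is used for smooth coefficients in \cite{HP}, with Bony's paraproduct \cite{Bony}. We place the derivatives outside the paraproduct, so that the constraint in \eqref{eq:cocanc} holds exactly.

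\begin{proposition}\label{prop:dini}
There are $\delta_0,c>0$, depending only on $\A_0$, such that the following holds whenever $[a]\leq\delta_0$ and $u\in\sobo^{k,\infty}(\R^n,V)$ has compact support.
\begin{enumerate}
\item We have
\[
\|u\|_{\besov^k_{1,\infty}}\leq c\big(\|\A u\|_{\lebe^1}+\|u\|_{\lebe^1}\big)\quad\text{and}\quad\|(\A-\A_0)u\|_{\besov^0_{1,\infty}}\leq c[a]\|u\|_{\besov^k_{1,\infty}}.
\]
\item If $\A_0$ is canceling, then $\|u\|_{\sobo^{k-1,q}}\leq c(\|\A u\|_{\lebe^1}+\|u\|_{\lebe^1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u=\sum_{j\geq0}u_j$, where $u_0$ has spectrum in $\{|\xi|\leq2\}$ and $u_j$ has spectrum in $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$ for $j\geq1$. Then $\|u\|_{\besov^k_{1,\infty}}=\sup_j2^{jk}\|u_j\|_{\lebe^1}<\infty$.

Let $\mathbb B=\sum_{|\alpha|=k}b_\alpha(x)\partial^\alpha$ be any operator, let $\mathbb B_0$ have constant coefficients $b_0$, and define $[b]$ relative to $b_0$. Let $b^j=b*\phi_j$, where $\phi_j=2^{jn}\phi(2^j\cdot)$ and $\phi$ is a real Schwartz function with integral one and spectrum in $\{|\xi|\leq\frac18\}$. Put
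\[
G_b\coloneqq\sum_{j\geq0}\sum_{|\alpha|=k}\partial^\alpha(b^j_\alpha u_j).
\]
Since $\omega_b$ is subadditive,
\[
\|b-b^j\|_{\lebe^\infty}+2^{-j|\beta|}\|\partial^\beta b^j\|_{\lebe^\infty}\leq c\,\omega_b(2^{-j})\qquad\text{for }1\leq|\beta|\leq k.
\]
Moreover, $\sum_j\omega_b(2^{-j})\leq c[b]$ and $\sum_jD^ku_j=D^ku$ in $\lebe^1$. The Leibniz rule and Bernstein's inequality show that the series for $G_b$ converges in $\lebe^1$, with
\begin{equation}\label{eq:G1}
\|G_b-\mathbb Bu\|_{\lebe^1}\leq c[b]\|u\|_{\besov^k_{1,\infty}}.
\end{equation}
Next,
\[
G_b-\mathbb B_0u=\sum_\alpha\partial^\alpha\sum_j(b^j_\alpha-b_{0,\alpha})u_j.
\]
The $j$th term of the inner sum is bounded pointwise by $c[b]|u_j|$, and for $j\geq1$ it has spectrum in $\{2^{j-2}\leq|\xi|\leq2^{j+2}\}$. The Littlewood--Paley characterizations therefore give
\begin{equation}\label{eq:G2}
\|G_b-\mathbb B_0u\|_{\besov^0_{1,\infty}}\leq c[b]\|u\|_{\besov^k_{1,\infty}},\qquad\|G_b-\mathbb B_0u\|_{\sobo^{-1,q}}\leq c[b]\|u\|_{\sobo^{k-1,q}}.
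\end{equation}

Taking $b=a$ in \eqref{eq:G1} and \eqref{eq:G2}, we obtain the second estimate in (a). Ellipticity gives $\|u\|_{\besov^k_{1,\infty}}\leq c(\|\A_0u\|_{\besov^0_{1,\infty}}+\|u\|_{\lebe^1})$. The first estimate in (a) follows by absorption.

For (b), let $S_x(\xi)=\A_x(\xi)^*\A_x(\xi)$ and $m=2k\dim V$, and write
\[
\det S_x(\xi)\operatorname{Id}_W-\A_x(\xi)\operatorname{adj}(S_x(\xi))\A_x(\xi)^*=\sum_{|\mu|=m}\xi^\mu L_\mu(x).
\]
Each $L_\mu(x)$ is a polynomial in $a(x)$. Composing this symbol on the right with $\A_x(\xi)$ gives zero, so
\begin{equation}\label{eq:syz}
\sum_{\mu+\alpha=\beta}L_\mu(x)A_\alpha(x)=0\qquad\text{for all $x$ and all }|\beta|=m+k.
\end{equation}
For the coefficients $a_0$ and $\xi\neq0$, the kernel of the symbol is $\operatorname{im}\A_0(\xi)$. By cancellation, the corresponding maps $L_{\mu,0}$ have no common kernel.

Put $\mathbb Bu=(L_\mu\A u)_\mu$ and $\mathbb B_0u=(L_{\mu,0}\A_0u)_\mu$. Then $\mathbb B_0$ is elliptic, $|\mathbb Bu|\leq c|\A u|$ and $[b]\leq c[a]$. The relations \eqref{eq:syz} are linear in $b$, so they hold for each $b^j$. Hence $\sum_\mu\partial^\mu(G_b)_\mu=0$. By Mikhlin's theorem, \eqref{eq:G2}, \eqref{eq:cocanc} and \eqref{eq:G1},
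\begin{align*}
\|u\|_{\sobo^{k-1,q}}&\leq c\big(\|\mathbb B_0u\|_{\sobo^{-1,q}}+\|u\|_{\lebe^1}\big)\\
&\leq c\big(\|\A u\|_{\lebe^1}+[a]\|u\|_{\besov^k_{1,\infty}}+[a]\|u\|_{\sobo^{k-1,q}}+\|u\|_{\lebe^1}\big).
\end{align*}
We use (a) for the second term and absorb the third.
\end{proof}

\section{Extension across Lipschitz graphs}\label{sec:ext}

We keep the notation of Section~\ref{sec:cont} and write $v=D^{k-1}u$. The first step is an approximation lemma of the kind familiar from regularity theory \cite{DS}. It involves only sets at a positive distance from $\partial U$.

\begin{lemma}\label{lem:approx}
Given $L$ and $\theta,\varepsilon,\varrho\in(0,1)$, there are $\delta,c>0$ with the following property. Let $[a]\leq\delta$, let $\psi$ be $L$-Lipschitz with $\psi(0)=0$, and put $Z'=Z_{\theta/2}(0,1)$ and $Z''=Z_{\theta/8}(0,2)$. For every $u\in\hold^\infty(\R^n,V)$ there is a solution $w$ on $Z'$ with
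\[
\|v-w\|_{\lebe^1(Z')}\leq\varepsilon\osc(v;Z'')+c\|\A u\|_{\lebe^1(Z'')}.
\]
If $u$ vanishes on a ball of radius $\varrho$ contained in $Z''$, we can take $w=0$.
\end{lemma}

\begin{proof}
It suffices to prove both statements with $\|v\|_{\lebe^1(Z'')}$ in place of $\osc(v;Z'')$. For the first, subtract from $u$ a polynomial of degree at most $k-1$. For the second, note that $\|v\|_{\lebe^1(Z'')}\leq c_\varrho\osc(v;Z'')$, because $v$ vanishes on the ball.

If either statement fails, there are $\psi_j$, $u_j$ and operators $\A_j$ with $[a_j]\to0$ such that $\|v_j\|_{\lebe^1(Z_j'')}=1$ and
\begin{equation}\label{eq:contra}
\|v_j-w\|_{\lebe^1(Z_j')}>\varepsilon+j\|\A_ju_j\|_{\lebe^1(Z_j'')}
\end{equation}
for all admissible $w$. Taking $w=0$ shows that $\|\A_ju_j\|_{\lebe^1(Z_j'')}\to0$. We may assume that $\psi_j\to\psi$ locally uniformly, and we let $Z''$ be the set belonging to $\psi$.

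Let $B\Subset Z''$ be a ball and let $\chi\in\hold_c^\infty(B)$. After subtracting polynomials of degree at most $k-2$, the $u_j$ are bounded in $\sobo^{k-1,1}(B)$, by Poincar\'e's inequality. Thus $\A_j(\chi u_j)$ is bounded in $\lebe^1$. By Proposition~\ref{prop:dini}(a), $\chi u_j$ is bounded in $\besov^k_{1,\infty}$, and hence precompact in $\sobo^{k-1,1}$. The same proposition shows that $(\A_j-\A_0)(\chi u_j)\to0$ as distributions.

Along a subsequence, $v_j$ therefore converges in $\lebe^1_{\mathrm{loc}}(Z'')$ to a solution $w$. In the second case $w$ vanishes on a ball, and so on the connected set $Z''$. For large $j$ the sets $Z_j'$ lie in a fixed compact subset of $Z''$, which contradicts \eqref{eq:contra}.
\end{proof}

We now describe the model situation. Let $\varphi$ be $L_0$-Lipschitz and $\Omega=\{x_n>\varphi(x')\}$. Let $G\subset\R^{n-1}$ be open and nonempty, and put $F=\R^{n-1}\setminus G$. We write $B'$ for balls in $\R^{n-1}$, fix $\kappa\in(0,1)$, and assume:
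\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} all proximal normals of $\Omega$ at points with $x'\in G$ belong to $N$;
\item\label{H2} for $z\in F$ and $r>0$, the set $F\cap B'(z,r)$ contains a ball of radius $\kappa r$.
\end{enumerate}
The closed set $S=\{x\colon x'\in F,\ x_n\leq\varphi(x')\}$ lies below the clamped part of the boundary.

\begin{proposition}\label{prop:ext}
Let $1\leq p<\infty$ and assume \ref{H1} and \ref{H2}. There are $\delta,c>0$, depending only on $\A_0$, $N$, $L_0$, $\kappa$ and $p$, such that the following holds if $[a]\leq\delta$. Every $u\in\hold_c^\infty(\R^n\setminus S,V)$ agrees on $\Omega$ with a compactly supported $Eu\in\sobo^{k,\infty}(\R^n,V)$ such that
\begin{equation}\label{eq:ext}
\|D^kEu\|_{\lebe^p(\R^n\setminus\Omega)}\leq c\big(\|\A u\|_{\lebe^p(\Omega)}+\|D^{k-1}u\|_{\lebe^p(\Omega)}\big).
\end{equation}
If $\A=\A_0$, the last term can be omitted. If $\varphi(0)=0$, $G\subset B'(0,2)$ and $\spt u\subset B(0,1)$, then $\spt Eu\subset B(0,R)$ with $R=R(n,L_0)$.
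\end{proposition}

\begin{proof}
We lower the clamped part of the graph by putting
\[
\psi=\varphi-\dist(\cdot,G),\qquad L=L_0+1.
\]
Then $\Omega\subset U$ and $U\setminus\Omega\subset S$. So the norms of $\A u$ and $v$ over $U$ and over $\Omega$ coincide. Define
\[
\Phi_\tau(y,r)\coloneqq r^{-n-1}\osc\big(v;Z_\tau(y,r)\big),\qquad\Phi\coloneqq\Phi_{1/2},
\]
and let $\|\cdot\|_p$ be the norm of $\lebe^p(\R^{n-1}\times(0,\infty),\mathrm dy\dif r)$.

\emph{Step 1: Two elementary estimates.} The map $x\mapsto(x',h(x))$ preserves measure and turns the sets $Z_\tau(y,r)$ into straight cylinders. For $z\in\R^{n-1}$ and $s>0$, the map $(y,r)\mapsto(y+rz,sr)$ has Jacobian $s$. Minkowski's inequality therefore gives
\begin{equation}\label{eq:avg}
\Big\|r^{-n}\int_{Z_\tau(y,r)}|g|\dif x\Big\|_p\leq c_\tau\|g\|_{\lebe^p(U)}.
\end{equation}
Together with Poincar\'e's inequality, this shows that $\|\Phi\|_p\leq c\|D^ku\|_{\lebe^p(U)}<\infty$.

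Next, cover the closure of $Z_\tau(0,1)$ by finitely many sets $Z_{1/2}(y_i,r_i)$ with connected union. Comparing constants on the overlaps, and then translating and scaling, we get $\Phi_\tau(y,r)\leq c_\tau\sum_i\Phi(y+ry_i,r_ir)$. Hence
\begin{equation}\label{eq:aperture}
\|\Phi_\tau\|_p\leq c_\tau\|\Phi\|_p.
\end{equation}

\emph{Step 2: Passing from one scale to the next.} Let $\tau_0,\theta_0,C_0$ be as in Proposition~\ref{prop:cont}. Let $\theta\leq\min\{\theta_0,\kappa\}$ and $\varepsilon>0$. We claim that if $[a]$ is small enough, depending on $\theta$ and $\varepsilon$, then for all $y$ and all $0<r\leq1$,
\begin{equation}\label{eq:decay}
\Phi(y,\theta r)\leq C_0\Phi_{\tau_0}(y,r)+\varepsilon\,\Phi_{\theta/8}(y,2r)+c_{\theta,\varepsilon}\,r^{-n}\int_{Z_{\theta/8}(y,2r)}|\A u|\dif x.
\end{equation}
After a translation and a dilation we may assume that $y=0$, $\psi(0)=0$ and $r=1$. Let $Z',Z''$ be as in Lemma~\ref{lem:approx}. Note that $Z'$ contains both $Z_{1/2}(0,\theta)$ and $Z_{\tau_0}(0,1)$.

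Suppose first that $B'(0,1)\subset G$. Then $\psi=\varphi$ on $B'(0,1)$, and Proposition~\ref{prop:cont} applies by \ref{H1}. For any solution $w$ on $Z'$ it gives
\[
\Phi(0,\theta)\leq C_0\Phi_{\tau_0}(0,1)+(\theta^{-n-1}+C_0)\|v-w\|_{\lebe^1(Z')}.
\]
Lemma~\ref{lem:approx}, used with a smaller $\varepsilon$, now yields \eqref{eq:decay}.

Otherwise, \ref{H2} provides a ball $B'(z,\kappa)\subset F\cap B'(0,2)$. On $B'(z,\kappa/2)$ we have $\varphi-\psi\geq\kappa/2$. So $u$ vanishes on
\[
\{|x'-z|<\kappa/2,\ \kappa/4<h<\kappa/2\}\subset Z'',
\]
and this set contains a ball of radius $\kappa/(8\lambda)$. Since $\Phi(0,\theta)\leq\theta^{-n-1}\|v\|_{\lebe^1(Z')}$, the second part of Lemma~\ref{lem:approx} yields \eqref{eq:decay}.

\emph{Step 3: Summing over all scales.} A change of variables gives
\[
\|\Phi\,\mathbf 1_{\{r\leq\theta\}}\|_p=\theta^{1/p}\|\Phi(y,\theta r)\mathbf 1_{\{r\leq1\}}\|_p,
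\]
while $\|\Phi\,\mathbf 1_{\{r>\theta\}}\|_p\leq c\theta^{-1}\|v\|_{\lebe^p(U)}$ by \eqref{eq:avg}. Inserting \eqref{eq:decay} and using \eqref{eq:avg} and \eqref{eq:aperture}, we find
\[
\|\Phi\|_p\leq\theta^{1/p}\big(C_0c_{\tau_0}+\varepsilon c_\theta\big)\|\Phi\|_p+c_{\theta,\varepsilon}\big(\|\A u\|_{\lebe^p(\Omega)}+\|v\|_{\lebe^p(\Omega)}\big).
\]
We choose $\theta$ with $\theta^{1/p}C_0c_{\tau_0}\leq\frac14$, then $\varepsilon$ with $\varepsilon c_\theta\leq\frac14$, and finally $\delta$. Since $\|\Phi\|_p$ is finite, we conclude that
\begin{equation}\label{eq:Phi}
\|\Phi\|_p\leq c\big(\|\A u\|_{\lebe^p(\Omega)}+\|v\|_{\lebe^p(\Omega)}\big).
\end{equation}
If $\A=\A_0$, then \eqref{eq:decay} holds for all $r>0$ and the term with $v$ does not arise.

\emph{Step 4: The extension.} On $\{h<0\}$ let $t$ be a regularized distance \cite[Chpt.~VI, \S2]{Stein}, normalized so that $|h|\leq t\leq c|h|$ and $|D^jt|\leq c_jt^{1-j}$. Choose $\eta\in\hold_c^\infty(B((\lambda+2)e_n,1))$ with $\int\eta=1$ and with vanishing moments of orders $1,\dots,k-1$. Put $Eu=u$ on $\overline U$ and
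\[
Eu(x)=\int_{\R^n}u(x+t(x)z)\,\eta(z)\dif z\qquad\text{if }h(x)<0.
\]
This involves only the values of $u$ on the ball $B_x=B(x+(\lambda+2)t(x)e_n,t(x))$, on which $t(x)<h<(2\lambda+2)t(x)$. It follows that $Eu$ has compact support. The last assertion of the proposition also follows, because there $h\leq2+\lambda$ on $B(0,1)$. Moreover, $B_x\subset Z_{1/K}(x',K|h(x)|)$ for some $K=K(n,L)$.

The operator $E$ reproduces polynomials $P$ of degree at most $k-1$. Writing it as an integral over $B_x$ and differentiating the kernel, we get
\begin{equation}\label{eq:EuP}
|D^j(Eu-P)(x)|\leq c\,t(x)^{-n-j}\int_{B_x}|u-P|\dif z\qquad\text{for }0\leq j\leq k.
\end{equation}
Taking for $P$ the Taylor polynomial of $u$ at $x$ shows that
\[
|D^j(Eu-u)(x)|\leq c\,t(x)^{k-j}\|D^ku\|_{\lebe^\infty}.
\]
Hence $Eu\in\sobo^{k,\infty}(\R^n,V)$. Choosing $P$ instead by Poincar\'e's inequality on $B_x$, we obtain from \eqref{eq:EuP} that
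\[
|D^kEu(x)|\leq c\,t(x)^{-n-1}\osc(v;B_x)\leq c\,\Phi_{1/K}(x',K|h(x)|).
\]
We integrate over $\{h<0\}$ and use \eqref{eq:aperture} and \eqref{eq:Phi}. Since $D^kEu=0$ on $U\setminus\Omega$, this proves \eqref{eq:ext}.
\end{proof}

\section{Proofs of the trace and Sobolev estimates}\label{sec:proofs}

We start with necessity. A domain need not look like a halfspace near a limiting normal, but it has a blow-up that is \emph{contained} in one, and this is enough.

\begin{lemma}\label{lem:nec}
In the setting of Theorem~\ref{thm:main}, suppose that one of \eqref{eq:sob}, \eqref{eq:trace} and \eqref{eq:korn} holds. Then $\A_{x_0}$ is boundary elliptic in direction $\nu$ for all $(x_0,\nu)\in\mathcal N(\Gamma)$. Likewise, in the setting of Theorem~\ref{thm:graph}, \eqref{eq:graph} implies boundary ellipticity in every limit of proximal normals.
\end{lemma}

\begin{proof}
Choose $x_j\in\Gamma$ with $x_j\to x_0$, and exterior balls $B(x_j-\rho_j\nu_j,\rho_j)$ with $\nu_j\to\nu$. In the setting of Theorem~\ref{thm:graph}, the $x_j$ need not converge, and $\A_{x_0}$ stands for $\A$. Choose $r_j\to0$ with $r_j/\rho_j\to0$ and $r_j/\dist(x_j,\Sigma)\to0$.

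In a fixed system of coordinates, and along a subsequence, the graphs bounding $(\Omega-x_j)/r_j$ converge locally uniformly to the graph of an $L$-Lipschitz function $\varphi_\infty$ with $\varphi_\infty(0)=0$. Its open epigraph satisfies
\[
\Omega_\infty\subset\{x\cdot\nu>0\}.
\]
In particular $\nu_n>0$, because $e_n\in\Omega_\infty$.

For $u\in\hold_c^\infty(\R^n,V)$, the maps $u((\cdot-x_j)/r_j)$ are admissible for large $j$. In the limit we obtain the assumed inequality on $\Omega_\infty$, for $\A_{x_0}$ and without lower order terms. In the case of \eqref{eq:trace} we use the measure $\mathrm dx'$ on the boundary. The limiting inequality extends to complex-valued maps.

Suppose that $\A_{x_0}(\zeta)b=0$, where $\zeta=\xi+\imag\nu$ and $b\neq0$. Take a cut-off function $\chi\in\hold_c^\infty(B(0,2))$ that equals one on $B(0,1)$. For $R\geq1$ put
\[
u_R(x)=\chi(x/R)e^{\imag\zeta\cdot x}b,\qquad g(x)=e^{-\nu\cdot x},\qquad m(R)=\|g\|_{\lebe^p(\Omega_\infty\cap B(0,R))},
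\]
where $p=1$ unless we are dealing with \eqref{eq:korn}. Then $|\A_{x_0}u_R|\leq cR^{-1}g$, while on $B(0,R)$ each $|D^ju_R|$ is a fixed positive multiple of $g$. Since $g\leq1$ on $\Omega_\infty$, we have $0<m(1)\leq m(R)\leq cR^n$. It therefore suffices to find $K>1$ with
\begin{equation}\label{eq:growth}
m(R)/m(KR)\to0\quad\text{as }R\to\infty,
\end{equation}
since this is incompatible with polynomial growth.

Korn's inequality gives $m(R)\leq cR^{-1}m(2R)$ directly. For the trace inequality, we integrate along vertical lines and test with $u_{\lambda R}$ to get
\[
m(R)\leq\frac1{\nu_n}\int_{|x'|<R}g(x',\varphi_\infty(x'))\dif x'\leq cR^{-1}m(2\lambda R).
\]
For the Sobolev inequality, we apply H\"older's inequality on $B(0,R)\cap\{0<x\cdot\nu<\sqrt R\}$, a set of measure at most $cR^{n-1/2}$. This gives
\[
m(R)\leq cR^{1-\frac1{2n}}\|g\|_{\lebe^q(\Omega_\infty\cap B(0,R))}+cR^ne^{-\sqrt R}\leq cR^{-\frac1{2n}}m(2R)+cR^ne^{-\sqrt R}.
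\]
In each case \eqref{eq:growth} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
If (b) holds, scaling at an interior point gives \eqref{eq:VS}, so $\A$ is elliptic. Lemma~\ref{lem:nec} gives the rest of (a).

Assume (a), and let $N$ be the closure of the set of proximal normals. It is nonempty, as we see by projecting an exterior point onto $\overline\Omega$. By \cite[Prop.~5.1]{GRVS}, an elliptic operator in dimension $n\geq2$ that is boundary elliptic in one direction is canceling. So \eqref{eq:VS} holds, and by mollification it applies to compactly supported maps in $\sobo^{k,\infty}$. Proposition~\ref{prop:ext} with $\A_0=\A$, $G=\R^{n-1}$ and $p=1$ gives
\[
\|D^{k-1}u\|_{\lebe^q(\Omega)}\leq c\|\A Eu\|_{\lebe^1(\R^n)}\leq c\|\A u\|_{\lebe^1(\Omega)}.\qedhere
\]
\end{proof}

The last inequality transfers to $\Omega$ every other full space estimate with right-hand side $\|\A u\|_{\lebe^1}$, such as the fractional estimates of \cite{VS}.

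\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Gagliardo's trace inequality on $\R^n\setminus\overline\Omega$ shows that (b) implies (c). By Lemma~\ref{lem:nec}, each of (c) and (d) implies (a).

Assume (a) and fix $1\leq p<\infty$. The commutator of $\A$ with a cut-off function has order $k-1$. By a partition of unity, it is therefore enough to treat maps $u\in\hold_\Gamma^\infty$ supported in $B(x_0,\rho)$, where $x_0\in\overline\Omega$ and we may choose $\rho>0$ depending on $x_0$.

We move $x_0$ to the origin, dilate by $1/\rho$, and let $\A_0$ be the operator frozen at $x_0$. Outside $B(0,1)$ we change the coefficients by composing them with the nearest point projection onto $\overline{B(0,1)}$. This does not change $\A u$, and now $[a]\to0$ as $\rho\to0$. We claim that for small $\rho$ there is an extension $Eu\in\sobo^{k,\infty}$ of $u|_\Omega$ that is supported in $B(0,R)$ and satisfies
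\begin{equation}\label{eq:local}
\|Eu\|_{\sobo^{k,p}(\R^n\setminus\overline\Omega)}+\|\A Eu\|_{\lebe^p(\R^n)}\leq c\big(\|\A u\|_{\lebe^p(\Omega)}+\|u\|_{\sobo^{k-1,p}(\Omega)}\big).
\end{equation}

If $x_0\notin\overline\Gamma$ and $\rho$ is small, then $u$ vanishes near $\partial\Omega$ and we take $Eu=\mathbf 1_\Omega u$.

Let $x_0\in\overline\Gamma$. The directions in which $\A_0$ is boundary elliptic form an open set. Indeed, if $\A_0(\xi_j+\imag\nu_j)$ is not injective, then $(\xi_j)$ is bounded by ellipticity, and we can pass to a limit. So $\A_0$ is boundary elliptic on a compact neighbourhood $N$ of $\{\nu\colon(x_0,\nu)\in\mathcal N(\Gamma)\}$. As $\mathcal N(\Gamma)$ is closed, $N$ contains all proximal normals at points of $\Gamma$ near $x_0$.

After a rotation, $\Omega$ coincides with the epigraph of an $L_0$-Lipschitz function $\varphi$, $\varphi(0)=0$, on a ball whose radius tends to infinity as $\rho\to0$. Put
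\[
G=\{x'\in B'(0,2)\colon(x',\varphi(x'))\in\Gamma\}.
\]
This set is open and nonempty, and \ref{H1} holds for small $\rho$. Condition \ref{H2} holds with $\kappa$ independent of $\rho$. If $|z|\geq2$ or $r\geq8$, we find the required ball outside $B'(0,2)$. Otherwise it is provided by the thickness of $\Sigma$.

The compact set $\spt u\cap\overline\Omega$ does not meet $S$. Multiplying $u$ by a cut-off function that equals one near this compact set, we may assume that $\spt u\cap S=\emptyset$. For small $\rho$, Proposition~\ref{prop:ext} now gives an extension supported in $B(0,R)$, where $\Omega$ coincides with the epigraph. The lower order derivatives of $Eu$ below the graph are estimated by integrating upwards from $x_n=-R$. So \eqref{eq:ext} implies \eqref{eq:local}.

For $p=1$, \eqref{eq:local} gives (b). For $p>1$, the Calder\'on--Zygmund inequality gives
\[
\|D^kEu\|_{\lebe^p(\R^n)}\leq c\|\A_0Eu\|_{\lebe^p(\R^n)}\leq c\|\A Eu\|_{\lebe^p(\R^n)}+c[a]\|D^kEu\|_{\lebe^p(\R^n)}.
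\]
For small $\rho$ we absorb the last term and obtain (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (a) and localize as in the previous proof, with $p=1$. For small $\rho$, Proposition~\ref{prop:dini}(b) applies to $Eu$. Together with \eqref{eq:local} it gives \eqref{eq:sob}.

Conversely, assume (b) and let $x_0\in\overline\Omega$. Choose $x_j\in\Omega$ with $x_j\to x_0$, and $r_j\to0$ with $r_j/\dist(x_j,\partial\Omega)\to0$. Testing with $u((\cdot-x_j)/r_j)$ and passing to the limit yields \eqref{eq:VS} for $\A_{x_0}$. Hence $\A_{x_0}$ is elliptic and canceling. Lemma~\ref{lem:nec} completes the proof.
\end{proof}

\section{Sharpness of the hypotheses and examples}\label{sec:sharp}

We first show that the Dini condition is optimal. The idea is that a non-Dini perturbation can absorb the whole source of a vortex ring, a little at each scale.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
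Averaging $\omega(t\,\cdot)$ over $t\in(\frac12,1)$ against a smooth weight, we may assume that $\omega$ is smooth on $(0,\infty)$. By concavity, $0\leq s\omega'(s)\leq\omega(s)$.

Let $\A_0u=(\mathrm du,\mathrm d^*u)$ on $2$-forms in $\R^4$. This operator is elliptic and canceling, and so are all operators sufficiently close to it, since the maps $L_\mu$ of Section~\ref{sec:dini} depend continuously on the coefficients.

Let $\mathcal C$ be a unit circle centred at the origin, and write $s=\dist(\cdot,\mathcal C)$. Let $\mu$ be the Hodge dual of the unit tangent field times arclength on $\mathcal C$. It is a closed $3$-form with measure coefficients and mean zero. The $2$-form $H=\mathrm d^*(-\Delta)^{-1}\mu$ is the convolution of $\mu$ with a kernel that is homogeneous of degree $-3$. It satisfies
\[
\A_0H=0\ \text{ off }\mathcal C,\qquad|D^jH|\leq c_js^{-2-j},\qquad|H(x)|\leq c|x|^{-4}\ \text{ for }|x|\geq2.
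\]
For $y\in\mathcal C$, the maps $\varepsilon^2H(y+\varepsilon\,\cdot)$ converge in $\hold^1_{\mathrm{loc}}$, away from the tangent line, to the field of that line. This field is homogeneous of degree $-2$ and vanishes nowhere. By Euler's identity and rotational symmetry, there is $s_0\in(0,1)$ such that $|DH|\geq cs^{-3}$ for $s\leq s_0$.

Let $r>0$ and $s_1\in(0,s_0/4)$ be small. Choose $\chi\in\hold_c^\infty((s_1,s_0),[0,1])$ with $\chi=1$ on $[2s_1,s_0/2]$ and $|\chi'(t)|\leq c/t$. Put
\[
\sigma(t)=\chi(t)\omega(rt),\qquad\ell(t)=\exp\Big(-\int_t^{\infty}\sigma(t')\frac{\dif t'}{t'}\Big).
\]
Since $\omega$ is not Dini, $\ell(s_1)\to0$ as $s_1\to0$ for fixed $r$. Off $\mathcal C$ we have
\[
D(\ell(s)H)=\ell(s)Y,\quad Y\coloneqq DH+\frac{\sigma(s)}sH\otimes\nabla s,\qquad\A_0(\ell(s)H)=\ell(s)\frac{\sigma(s)}s\A_0(\nabla s)H.
\]
If $r$ is small, then $|Y|\simeq s^{-3}$ and $|DY|\leq cs^{-4}$ for $s\leq s_0$. Define a smooth field of linear maps, supported in $\{s_1\leq s\leq s_0\}$, by
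\[
b(x)[X]=-\frac{\sigma(s)}s\,\frac{\langle Y,X\rangle}{|Y|^2}\,\A_0(\nabla s)H.
\]
Then $\A_0(\ell(s)H)+b[D(\ell(s)H)]=0$ off $\mathcal C$. Moreover, $|b|+s|Db|\leq c\,\omega(rs)$. Treating the cases $|x-y|\geq s(x)/2$ and $|x-y|<s(x)/2$ separately and using concavity, we get
\begin{equation}\label{eq:modulus}
|b(x)-b(y)|\leq c\,\omega(r|x-y|),
\end{equation}
with $c$ independent of $r$ and $s_1$.

For $R\geq4$, cut off $\ell(s)H$ in the regions $\{s_1/2<s<s_1\}$ and $\{R<|x|<2R\}$, where $b=0$. This gives a smooth $u$ with compact support in $B(0,2R)$ and
\[
\|\A_0u+b[Du]\|_{\lebe^1}\leq c\big(\ell(s_1)+R^{-1}\big),\qquad\|u\|_{\lebe^1}\leq c\log R,\qquad\|u\|_{\lebe^{4/3}}\geq c^{-1}.
\]

For $j\geq j_0$ take $R=j$ and $r=r_j=4^{-j}$, and choose $s_1$ with $\ell(s_1)\leq1/j$. Let $u_j$ and $b_j$ be the resulting maps composed with $x\mapsto(x-2^{-j}e_1)/r_j$. If $j_0$ is large, they are supported in pairwise disjoint balls in $B(0,1)$, and $\sum_jb_j$ is uniformly small. So
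\[
\A\coloneqq\A_0+\sum_{j\geq j_0}b_j[D\,\cdot\,]
\]
is elliptic and canceling at every point. By \eqref{eq:modulus} and the disjointness of the supports, $\omega_a\leq c\,\omega$. Finally,
\[
\|\A u_j\|_{\lebe^1}+\|u_j\|_{\lebe^1}\leq c\big(j^{-1}+r_j\log j\big)\|u_j\|_{\lebe^{4/3}},
\]
so \eqref{eq:sob} fails.
\end{proof}

We turn to the geometric hypotheses. Operators to which our results apply, but which are not $\C$-elliptic, are plentiful. If the complex characteristic variety of an elliptic operator has dimension less than $n/2$, then its image under $\zeta\mapsto\operatorname{Im}\zeta$ is a null set. Such an operator is boundary elliptic in almost every direction.

The next two examples use a variant of \cite[Counterexample~3.4]{GR}, namely
\begin{equation}\label{eq:model}
\A u=(\partial_1u+\imag\partial_2u,\ \partial_3u),\qquad u\colon\R^3\to\C\simeq\R^2.
\end{equation}
It is elliptic and canceling, and it is boundary elliptic in direction $\nu$ exactly when $\nu_3\neq0$.

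\begin{example}[Corners]\label{ex:corners}
The faces of the two wedges $\Omega_\pm=\{x_1>\pm|x_3|\}$ have the same normals $(1,0,\pm1)/\sqrt2$. The reentrant wedge $\Omega_-$ has no other proximal normals, so \eqref{eq:graph} holds on it, although $e_1$ lies between the two face normals. For the convex wedge $\Omega_+$, the vector $e_1$ is a proximal normal at the edge, and \eqref{eq:graph} fails. It still fails for maps that vanish near the edge, as these are dense in $\sobo^{1,1}$. So some thickness assumption on the clamped set is needed.

Corners can also restore the estimates. Let $\Omega=B(0,2)\setminus K$ with free boundary $\Gamma=\partial K$. Then \eqref{eq:sob}, \eqref{eq:trace} and \eqref{eq:korn} all fail if $K$ is the closed unit ball. They all hold if $K$ is the octahedron $\{|x_1|+|x_2|+|x_3|\leq1\}$.
\end{example}

\begin{example}[Beyond Lipschitz graphs]
Let $z=x_1+\imag x_2$ and $\Omega=\{|x_3|<|z|\}$. This domain satisfies a uniform interior cone condition, and it is Lipschitz away from the origin. All its proximal normals have $|\nu_3|=1/\sqrt2$, so \eqref{eq:model} is boundary elliptic in every limiting normal. However, $z^{-2}$ is a solution on $\Omega$. Cutting it off at $|x|\simeq\varepsilon$ and $|x|\simeq1$ gives maps with
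\[
\|\A u\|_{\lebe^1(\Omega)}\leq c\quad\text{and}\quad\|u\|_{\lebe^{3/2}(\Omega)}\simeq|\log\varepsilon|^{2/3}.
\]
Thus the Lipschitz graph in Theorem~\ref{thm:graph} cannot be replaced by a cone condition.
\end{example}

\begin{remark}[Interior ellipticity]\label{rem:hyp}
Theorems~1.2 and~1.3 of \cite{GRVS}, in the first arXiv version, state that boundary ellipticity alone implies the trace inequality on a halfspace. This requires ellipticity as an additional hypothesis. For $k=2$, the operator $\partial_n^2$ is boundary elliptic in direction $e_n$ but does not control tangential derivatives on $\{x_n=0\}$.

For $k=1$ and $n\geq3$, let $\A=\partial_n+\sum_{j<n}B_j\partial_j$ with real symmetric matrices $B_j$ that do not all commute. It is boundary elliptic in direction $e_n$. Take a solution of $\A u=0$ with $u(\cdot,1)\in\hold_c^\infty$, and cut it off in a thin layer above $x_n=1$. The trace inequality would give $\|u(\cdot,0)\|_{\lebe^1}\leq c\|u(\cdot,1)\|_{\lebe^1}$. By Brenner's theorem \cite{Brenner}, this estimate forces the $B_j$ to commute.

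The Sobolev inequality of \cite{GRVS} assumes ellipticity and is not affected, and our proofs do not use the trace theorems of that paper. We do not know a characterization of the non-elliptic operators that satisfy the $\lebe^1$-trace inequality.
\end{remark}

\end{document}
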